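\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{\bf On the Josephson effect \\ in the Thomas--Fermi limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Gross--Pitaevskii equation in dimensions one, two and three with a potential that has several wells. We work in the Thomas--Fermi limit, where the nonlinearity is as large as the barriers. We prove that the masses and phases of the condensates in the wells obey the Josephson equations on exponentially long time intervals. For two wells, the phase difference follows a pendulum for exponentially many periods, and the frequency is computed to leading order from the Hastings--McLeod solution of the Painlev\'e-II equation. An imbalance of order one between the wells stays frozen for an exponentially long time. The proof rests on an almost conserved quadratic form, obtained by gluing together the numbers of Bogoliubov quasi-particles of the separate wells.
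\end{abstract}

\section{Introduction}

Two Bose--Einstein condensates separated by a barrier exchange atoms at a rate proportional to the sine of their phase difference. This Josephson effect has been observed in double wells and in arrays of wells \cite{Albiez,Cat,Levy}. It is modelled by the Gross--Pitaevskii equation
\begin{equation}\label{GP}
iu_t+\eps^2\Delta u-V(x)u-|u|^2u=0,\qquad x\in\R^d,\quad d\in\{1,2,3\},
\end{equation}
in which the limit $\eps\to0$ is the Thomas--Fermi limit. We assume throughout that
\begin{itemize}
\item $V$ is smooth, its derivatives of order at least two are bounded, and $V(x)\geq c|x|^2-C$;
\item $0$ is a regular value of $V$, and $\{V<0\}$ has $k\geq2$ connected components $\Omega_1,\dots,\Omega_k$, which we call the wells.
\end{itemize}
The basic example is the harmonic potential $|x|^2-1$ cut in two by a Gaussian barrier. The Cauchy problem is globally well posed in $\Sigma=\{u\in H^1(\R^d): xu\in L^2(\R^d)\}$, with $u\in C(\R;\Sigma)\cap C^1(\R;\Sigma^*)$, and it conserves the energy
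$$
E_\eps(u)=\int_{\R^d}\Big(\eps^2|\nabla u|^2+V|u|^2+\frac12|u|^4\Big)dx
$$
(see \cite[Section 9.2]{Caz}). Let $\sigma_j(x)$ be the distance from $x$ to $\Omega_j$ in the Agmon metric $\max(V,0)\,dx^2$, and let $S_{jl}$ be the distance between $\Omega_j$ and $\Omega_l$ in this metric. The size of the tunnelling effect is measured by
$$
\kappa=e^{-S/\eps},\qquad S=\min_{j\neq l}S_{jl}>0 .
$$

The ground state in a single well is well understood. Its density converges to the negative part of $V$ \cite{IM}. Gallo and Pelinovsky \cite{GP} proved, for the harmonic potential, that its edge is described by the Hastings--McLeod solution \cite{HM} of the Painlev\'e-II equation. Karali and Sourdis \cite{KS} treated general planar potentials.

This boundary layer appears in the physics literature in the work of Dalfovo, Pitaevskii and Stringari \cite{DPS}. One of their purposes was dynamical: the layer fixes the amplitude of the tail of a condensate under a barrier, and hence the current between two condensates. According to \cite{DPS,SFGS,ZSL}, a solution which consists of one ground state in each well, with chemical potentials $\mu_j$ and phases $\theta_j$, should keep this form and evolve by the Josephson equations
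\begin{equation}\label{Jos}
\dot\theta_j=-\mu_j,\qquad \chi_j\dot\mu_j=2\sum_{l\neq j}J_{jl}\sin(\theta_j-\theta_l).
\end{equation}
Here $\chi_j$ is the derivative of the mass of the $j$-th condensate with respect to $\mu_j$, and the couplings $J_{jl}$ are exponentially small.

Rigorous reductions of (\ref{GP}) to finitely many modes are known when the nonlinearity is a small perturbation, so that the solution is carried by the lowest eigenfunctions of the linear operator. We refer to Grecchi, Martinez and Sacchetti \cite{GMS}, Sacchetti \cite{Sac}, Bambusi and Sacchetti \cite{BS}, Marzuola and Weinstein \cite{MW}, and Goodman, Marzuola and Weinstein \cite{GMW}. For interactions of order one and distant wells, Olgiati, Rougerie and Spehner \cite{ORS} studied the stationary many-body problem. We know of no derivation of the dynamics (\ref{Jos}) in the Thomas--Fermi regime, where each condensate involves an unbounded number of linear modes.

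We give such a derivation here. Theorem \ref{th1} in Section 2 justifies (\ref{Jos}) for any number of wells, without any symmetry or non-resonance condition, on time intervals of length up to $\kappa^{-3/4+\delta}$. It also shows that an imbalance of order one persists for a time $\kappa^{-1/2+\delta}$. Theorem \ref{th2} in Section 3 gives the asymptotic behaviour of $\chi_j$ and $J_{jl}$. Theorem \ref{th3} in Section 4 deduces that, for two wells, $\theta_1-\theta_2$ follows a pendulum of frequency $\omega$ during up to $\kappa^{-1/4+\delta}$ periods. For $d=1$, if $x_1$ and $x_2$ are the ends of the barrier, this frequency satisfies
\begin{equation}\label{omega1}
\omega^2\underset{\eps\to0}{\sim}\frac{2\eps^2}{\pi}\,|V'(x_1)V'(x_2)|^{1/2}\Big(\frac1{|\Omega_1|}+\frac1{|\Omega_2|}\Big)\exp\Big(-\frac1\eps\int_{x_1}^{x_2}\sqrt{V}\,dx\Big).
\end{equation}
A similar formula holds for $d=2,3$.

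The difficulty is that one period lasts about $\kappa^{-1/2}$, while the linearized equation has time-dependent coefficients of order one. The natural Lyapunov functional is the energy minus the masses in the wells, weighted by the $\mu_j$. It is not conserved, because excitations of high energy cross the barrier freely, and it leads to a Gronwall factor which is exponential in the total variation of $\theta_1-\theta_2$.

We use instead the \emph{number} of Bogoliubov quasi-particles. For one well, this is a positive quadratic form conserved by the linearized flow. Away from the well it agrees with the squared $L^2$ norm up to exponentially small terms, and so it depends there neither on the phase nor on the chemical potential. The forms attached to different wells can therefore be glued into a single form, which is conserved up to a relative error of order $\kappa$ per unit time.

To our knowledge this gluing is new. The filling of wells and the weighted estimates follow Agmon \cite{Agmon} and Helffer and Sj\"ostrand \cite{HS}. The modulation method follows Weinstein \cite{W}, and the integral formula for the sign of an operator is classical \cite{Kato}. Three lemmas stated in Section 2 are proved in Sections 5, 6 and 7.

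\paragraph{Notations.}
The parameter $\eps$ is always sufficiently small, and $c,C$ are positive constants independent of $\eps$.
\begin{itemize}
\item $A\preceq B$ means that $A\leq C_\eps B$, where $\eps\log C_\eps\to0$ as $\eps\to0$. The factor $C_\eps$ does not depend on time, on the initial data, or on the parameters $\theta$ and $\mu$. We write $A=\tO(B)$ if $|A|\preceq B$.
\item $L^2=L^2(\R^d;\mathbb{C})$ is a \emph{real} Hilbert space, with $(f,g)=\Re\int f\bar g$ and norm $\|\cdot\|$. The same bracket denotes the duality between $\Sigma$ and $\Sigma^*$, and $\|f\|_\Sigma^2=\|\nabla f\|^2+\|f\|^2+\|xf\|^2$.
\item $D_j=\min(\sigma_j,S)$ for $1\leq j\leq k$, $D_0=0$, and $\|f\|_j=\|e^{D_j/\eps}f\|_\Sigma+\|e^{D_j/\eps}f\|_{L^\infty}$. The functions $D_j$ are bounded and Lipschitz, with $|\nabla D_j|^2\leq|V|$. For distinct $j,l\geq1$, we have $D_j+D_l\geq S$.
\item $N(u)=|u|^2u$, and $N'(u)w=2|u|^2w+u^2\bar w$.
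\end{itemize}

\section{Justification of the Josephson equations}

We isolate each well by filling the others. Let
$$
H=-\eps^2\Delta+V,\qquad P=-\eps^2\Delta+|V|,\qquad W_j=2|V|\one_{\Omega_j},\qquad H_j=P-W_j=H+\sum_{l\neq j}W_l .
$$
Fix $\mu_*>0$ such that $V$ has no critical value in $[-\mu_*,0]$, and put $I=[-\mu_*,\eps]$.

\begin{lem}\label{agmon}
We have $P\geq c\eps^{2/3}$. Let $\Phi$ be a fixed bounded Lipschitz function with $|\nabla\Phi|^2\leq|V|$. Then, uniformly in $\mu\in I$ and $\tau\in\R$, the function $v=(P-\mu+i\tau)^{-1}f$ satisfies
$$
(1+|\tau|)\|e^{\Phi/\eps}v\|+(1+|\tau|)^{1/2}\|e^{\Phi/\eps}v\|_\Sigma\preceq\|e^{\Phi/\eps}f\| .
$$
If $\tau=0$, then also $\|e^{\Phi/\eps}v\|_{L^\infty}\preceq\|e^{\Phi/\eps}f\|$.
\end{lem}

\begin{lem}\label{well}
For $\mu\in I$, the equation $(H_j-\mu)\eta+\eta^3=0$ has a unique positive solution $\eta_j=\eta_j(\mu)\in\Sigma$. It is uniformly bounded and depends smoothly on $\mu$. Define
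$$
\rho_j=\partial_\mu\eta_j,\qquad L_-=H_j-\mu+\eta_j^2,\qquad L_+=L_-+2\eta_j^2,
$$
and the real-linear self-adjoint operator
$$
\cL_jf=L_+\Re f+i\big(L_-\Im f+(\Im f,\rho_j)\rho_j\big).
$$
Then $L_-\eta_j=0$, $L_+\rho_j=\eta_j$, $(\eta_j,\rho_j)\geq c$, and
$$
\|\eta_j\|_j+\|\rho_j\|_j+\|\partial_\mu\rho_j\|_j\preceq1,\qquad \|f\|^2\preceq(\cL_jf,f),\qquad \|\cL_j^{-1}f\|_j\preceq\|e^{D_j/\eps}f\| .
$$
\end{lem}

On functions $f$ with $(f,i\rho_j)=0$, the operator $\cL_j$ coincides with the linearization $H_j-\mu+N'(\eta_j)$. In the next lemma, $((1+X_j)f,f)$ is the number of quasi-particles carried by $f$.

\begin{lem}\label{qp}
For $\mu\in I$, there is a bounded real-linear self-adjoint operator $X_j$ on $L^2$, of class $C^1$ in $\mu$, such that
\begin{enumerate}
\item[(i)] $\|e^{D_j/\eps}X_jf\|+\|X_jf\|_\Sigma+\|(\partial_\mu X_j)f\|\preceq\|f\|$;
\item[(ii)] $\|f\|^2\preceq((1+X_j)f,f)$;
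\item[(iii)] $(X_jf,-i\cL_jf)=\Im\int\eta_j^2f^2$ for every $f\in\Sigma$ with $(f,i\rho_j)=0$.
\end{enumerate}
\end{lem}

The coefficients of (\ref{Jos}) are defined at $\mu=0$ by
\begin{equation}\label{coef}
\chi_j=2(\eta_j,\rho_j),\qquad J_{jl}=J_{lj}=(P\eta_j,\eta_l)=\int(W_j-\eta_j^2)\eta_j\eta_l\,dx\quad(j\neq l).
\end{equation}
For $\theta\in\R^k$ and $\mu\in I^k$, we set
$$
\Psi_0(\theta,\mu)=\sum_{j=1}^ke^{i\theta_j}\eta_j(\mu_j).
$$
The sets $\mathcal B_j=\{\sigma_j<S/2\}$ are disjoint, and $n_j(t)=\int_{\mathcal B_j}|u(x,t)|^2dx$ is the mass of the solution in the $j$-th well.

\begin{theo}\label{th1}
Let $0<\delta<a<3/4$. For $\eps$ sufficiently small, the following holds. Let $\theta^0\in\R^k$ and $\mu^0\in[-\mu_*/2,\eps/2]^k$. If $a>1/2$, assume in addition that $|\mu^0|\leq\kappa^{2a-1}$. Let $u$ be a solution of (\ref{GP}) with
$$
\|u(0)-\Psi_0(\theta^0,\mu^0)\|_\Sigma\leq\kappa^a .
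$$
Then there are $C^1$ functions $\theta(t)$ and $\mu(t)$, with $|\theta(0)-\theta^0|+|\mu(0)-\mu^0|\preceq\kappa^a$, such that for $0\leq t\leq\kappa^{-a+\delta}$,
\begin{gather}
\|u(t)-\Psi_0(\theta(t),\mu(t))\|_\Sigma\preceq\kappa^a,\label{res1}\\
|\dot\theta_j+\mu_j|+\Big|\chi_j\dot\mu_j-2\sum_{l\neq j}J_{jl}\sin(\theta_j-\theta_l)\Big|\preceq\kappa^{2a}.\label{res2}
\end{gather}
If $a\leq1/2$, then moreover $|\mu(t)-\mu^0|+|n_j(t)-n_j(0)|\preceq\kappa^a$ on the same interval.
\end{theo}

\begin{rem}
The largest $J_{jl}$ equals $\kappa\, e^{o(1/\eps)}$ by Theorem \ref{th2}. Hence, for $a>1/2$, the error in (\ref{res2}) is exponentially small compared with the Josephson current. The threshold $a=1/2$ cannot be lowered for this purpose of following the oscillations, because their amplitude in $\mu$ is $\kappa^{1/2}e^{o(1/\eps)}$.
\end{rem}

\begin{rem}
For $a\leq1/2$ the chemical potentials may differ by quantities of order one, and the last assertion is a form of the macroscopic self-trapping predicted in \cite{SFGS}. The time reached in this case is slightly shorter than $\kappa^{-1/2}$. We do not claim that the time scales are optimal, and we do not treat perturbations of size polynomial in $\eps$.
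\end{rem}

The proof of Theorem \ref{th1} occupies the next four subsections.

\subsection{Construction of the approximate solution}

The space $\Sigma\cap L^\infty$ is an algebra. If $\Phi\geq0$ is Lipschitz, multiplication by $e^{-\Phi/\eps}$ has norm $\mathcal O(\eps^{-1})$ on this space. For distinct indices $j,l,m\geq1$, we have $D_j+D_l\geq S$, $D_j+D_l+D_m\geq3S/2$, and $D_l=S$ on $\Omega_j$. Therefore
\begin{equation}\label{prod}
\|fg\|_0\preceq\kappa\|f\|_j\|g\|_l,\qquad\|W_jg\|_j\preceq\kappa\|g\|_l,\qquad\|fgh\|_0\preceq\kappa^{3/2}\|f\|_j\|g\|_l\|h\|_m ,
\end{equation}
and $\|fg\|_j\preceq\|f\|_j\|g\|_0$. In particular $|J_{jl}|\preceq\kappa$. In this subsection, error terms are measured in $\|\cdot\|_0$.

We expand $N(\Psi_0)$ and use the equation for $\eta_j$. The terms with three distinct indices are $\tO(\kappa^{3/2})$, so that
$$
H\Psi_0+N(\Psi_0)=\sum_je^{i\theta_j}(\mu_j\eta_j+r_j)+\tO(\kappa^{3/2}),
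$$
where
$$
r_j(\theta,\mu)=\sum_{l\neq j}\Big[e^{i(\theta_l-\theta_j)}(2\eta_j^2-W_j)+e^{-i(\theta_l-\theta_j)}\eta_j^2\Big]\eta_l .
$$
By (\ref{prod}) and Lemma \ref{well}, $r_j$ and its first derivatives in $(\theta,\mu)$ are $\tO(\kappa)$ in the norm $\|\cdot\|_j$. Define
$$
\beta_j(\theta)=\frac2{\chi_j}\sum_{l\neq j}J_{jl}\sin(\theta_j-\theta_l),\qquad s_j(\theta)=r_j(\theta,0)-i\beta_j(\theta)\rho_j(0),\qquad z_j(\theta)=-\cL_j(0)^{-1}s_j(\theta).
$$
By (\ref{coef}), $\Im s_j$ is orthogonal to $\eta_j(0)$. Pairing $\cL_j(0)z_j=-s_j$ with $i\eta_j(0)$ gives $(\Im z_j,\rho_j(0))=0$. Thus
\begin{equation}\label{zeq}
\big(H_j+N'(\eta_j(0))\big)z_j=-s_j,\qquad\|z_j\|_j+\|\partial_\theta z_j\|_j\preceq\kappa .
\end{equation}
Our approximate solution and its residual are
$$
\Psi=\Psi_0+Z,\quad Z=\sum_je^{i\theta_j}z_j,\qquad
\cR=H\Psi+N(\Psi)-i\sum_j\big(-\mu_j\partial_{\theta_j}\Psi+\beta_j\partial_{\mu_j}\Psi\big).
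$$
The terms of $\cR$ that do not contain $Z$ add up to $\sum_je^{i\theta_j}s_j+\tO(\kappa^{3/2}+\kappa|\mu|)$. For $l\neq j$, the products $W_lz_j$ and $\eta_lz_j$ are $\tO(\kappa^2)$. Hence (\ref{zeq}) gives
$$
HZ+N'(\Psi_0)Z=-\sum_je^{i\theta_j}s_j+\tO(\kappa^2+\kappa|\mu|).
$$
The remaining terms are at least quadratic in $Z$, or of the form $\mu_j\partial_{\theta_j}Z$. We conclude that
\begin{equation}\label{resid}
\|\cR\|_\Sigma\preceq\kappa^{3/2}+\kappa|\mu|,\qquad\theta\in\R^k,\ \mu\in I^k .
\end{equation}

\subsection{Modulation equations}

We write $u=\Psi(\theta,\mu)+w$ and $w_j=e^{-i\theta_j}w$, and we impose
\begin{equation}\label{orth}
(w_j,i\rho_j)=(w_j,\eta_j)=0,\qquad1\leq j\leq k .
\end{equation}
From now on, $\eta_j,\rho_j,\cL_j,X_j$ are evaluated at $\mu_j$. The Jacobian matrix of the conditions (\ref{orth}) with respect to $(\theta,\mu)$ is diagonal with entries $-(\eta_j,\rho_j)\leq-c$, up to an error $\tO(\kappa+\|w\|)$. By the contraction principle, (\ref{orth}) can be solved at $t=0$ with
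$$
|\theta(0)-\theta^0|+|\mu(0)-\mu^0|+\|w(0)\|_\Sigma\preceq\kappa^a .
$$
By the implicit function theorem, $\theta$ and $\mu$ extend as $C^1$ functions of $t$. We work on the largest interval $[0,T]\subset[0,\kappa^{-a+\delta}]$ on which
\begin{equation}\label{boot}
\mu\in I^k,\qquad\|w\|_\Sigma\leq\kappa^{a-\delta/3},\qquad|\mu|\leq\kappa^{2a-1-\delta/3}.
\end{equation}

Define
$$
A_j=\dot\theta_j+\mu_j,\qquad B_j=\dot\mu_j-\beta_j(\theta),\qquad F=\cR-i\sum_j\big(A_j\partial_{\theta_j}\Psi+B_j\partial_{\mu_j}\Psi\big).
$$
Then
\begin{equation}\label{weq}
i\Psi_t=H\Psi+N(\Psi)-F,\qquad iw_t=Hw+N'(\Psi)w+Q+F,
\end{equation}
where $Q=2|w|^2\Psi+w^2\bar\Psi+|w|^2w$. Since $d\leq3$, the Sobolev inequality gives $\|Q\|\preceq\|w\|_\Sigma^2$. In the frame of the $j$-th well, using (\ref{orth}), the equation for $w$ becomes
\begin{equation}\label{wj}
i\partial_tw_j=\cL_jw_j+A_jw_j+m_j+e^{-i\theta_j}(Q+F),
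\end{equation}
with
$$
m_j=\Big(N'(e^{-i\theta_j}\Psi)-N'(\eta_j)-\sum_{l\neq j}W_l\Big)w_j .
$$
The term $m_j$ is not small, but it is concentrated in the other wells. Indeed, $|m_j|\preceq(\kappa+\sum_{l\neq j}e^{-D_l/\eps})|w|$, and so
\begin{equation}\label{mj}
\|e^{-D_j/\eps}m_j\|\preceq\kappa\|w\| .
\end{equation}

We differentiate (\ref{orth}) in time and insert (\ref{wj}). The operator $\cL_j$ does not contribute, because
$$
(\cL_jw_j,i\eta_j)=(\Im w_j,L_-\eta_j)=0,\qquad(\cL_jw_j,\rho_j)=(w_j,\eta_j)=0 .
$$
The contributions of $F-\cR$ are $-(\eta_j,\rho_j)A_j$ and $-(\eta_j,\rho_j)B_j$, up to $\tO(\kappa(|A|+|B|))$. With (\ref{mj}) and $|\dot\mu|\preceq\kappa+|B|$, we obtain
$$
|A|+|B|\preceq\mathfrak e+(\kappa+\|w\|)(|A|+|B|),\qquad\text{where}\quad\mathfrak e:=\|\cR\|_\Sigma+\kappa\|w\|_\Sigma+\|w\|_\Sigma^2 .
$$
By (\ref{boot}) the last term can be absorbed, and
\begin{equation}\label{AB}
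|A|+|B|+\|F\|_\Sigma\preceq\mathfrak e .
\end{equation}

\subsection{An almost conserved functional}

Let $p_j=\Im\int\eta_j^2w_j^2\,dx$. These quantities are of the order of $\|w\|^2$ and have no small factor. We compute three time derivatives in which they appear, and then combine them so that the $p_j$ cancel.

\vspace{.2cm}
{\bf Step 1. The $L^2$ norm.} By (\ref{prod}), $\Psi^2=\sum_je^{2i\theta_j}\eta_j^2+\tO(\kappa)$ in $L^\infty$. Hence (\ref{weq}) and (\ref{AB}) give
\begin{equation}\label{d1}
\frac d{dt}\|w\|^2=-2\Im\int\bar\Psi^2w^2\,dx+2(w,-i(Q+F))=-2\sum_jp_j+\tO(\mathfrak e\|w\|_\Sigma).
\end{equation}

{\bf Step 2. The quasi-particle corrections.} The function $(X_jw_j,w_j)$ is $C^1$ in time, because $X_j$ maps $L^2$ into $\Sigma$ and $w\in C([0,T];\Sigma)\cap C^1([0,T];\Sigma^*)$. By (\ref{wj}) and Lemma \ref{qp}(iii), its derivative is
$$
2p_j+2\big(X_jw_j,-i[A_jw_j+m_j+e^{-i\theta_j}(Q+F)]\big)+\dot\mu_j((\partial_\mu X_j)w_j,w_j).
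$$
The essential point is that, by Lemma \ref{qp}(i) and (\ref{mj}),
$$
|(X_jw_j,im_j)|\leq\|e^{D_j/\eps}X_jw_j\|\,\|e^{-D_j/\eps}m_j\|\preceq\kappa\|w\|^2 .
$$
The other terms are estimated by (\ref{AB}), and we find
\begin{equation}\label{d2}
\frac d{dt}(X_jw_j,w_j)=2p_j+\tO(\mathfrak e\|w\|_\Sigma).
\end{equation}

{\bf Step 3. The relative energy.} Let $g(v)=Hv+N(v)$, and
$$
\mathcal E=E_\eps(u)-E_\eps(\Psi)-2(g(\Psi),w).
$$
The functions $g(\Psi)$, $\Psi_t$ and $F$ belong to $\Sigma$. Since $E_\eps(u)$ is conserved and $u_t=-ig(u)$,
$$
\dot{\mathcal E}=-2\big(ig(\Psi),g(u)-g(\Psi)\big)-2\big(\Psi_t,Hw+N'(\Psi)w\big).
$$
We substitute $ig(\Psi)=-\Psi_t+iF$ and obtain
$$
\dot{\mathcal E}=2(\Psi_t,Q)-2\big(iF,g(u)-g(\Psi)\big).
$$
The last term is $\tO(\mathfrak e\|w\|_\Sigma)$. Moreover, $\Psi_t=-i\sum_j\mu_je^{i\theta_j}\eta_j+\tO(\kappa+\mathfrak e)$ in $L^2$, and by (\ref{prod}),
$$
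(-ie^{i\theta_j}\eta_j,Q)=\big(-i\eta_j,\,2|w|^2\eta_j+w_j^2\eta_j\big)+\tO(\kappa\|w\|^2+\|w\|_\Sigma^3).
$$
The scalar product on the right equals $-p_j$. Therefore
\begin{equation}\label{d3}
\dot{\mathcal E}=-2\sum_j\mu_jp_j+\tO(\mathfrak e\|w\|_\Sigma).
\end{equation}

{\bf Step 4. Gluing.} For a constant $1\leq\Lambda\preceq1$, define
$$
\mathcal N=\|w\|^2+\sum_j(X_jw_j,w_j),\qquad\mathcal F=\mathcal E+\sum_j\mu_j(X_jw_j,w_j)+\Lambda\mathcal N .
$$
By (\ref{d1}), (\ref{d2}), (\ref{d3}) and $|\dot\mu|\preceq\kappa+\mathfrak e$,
\begin{equation}\label{dF}
|\dot{\mathcal F}|\preceq\mathfrak e\|w\|_\Sigma .
\end{equation}
It remains to check that $\mathcal F$ is coercive. Since $D_j\geq S/2$ outside $\mathcal B_j$ and $X_j$ is self-adjoint, Lemma \ref{qp}(i) gives $\|X_j-\one_{\mathcal B_j}X_j\one_{\mathcal B_j}\|\preceq\kappa^{1/2}$. The sets $\mathcal B_j$ are disjoint, so
$$
\mathcal N=\int_{\R^d\setminus\bigcup\mathcal B_j}|w|^2dx+\sum_j\big((1+X_j)\one_{\mathcal B_j}w_j,\one_{\mathcal B_j}w_j\big)+\tO(\kappa^{1/2}\|w\|^2).
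$$
Lemma \ref{qp}(ii) now yields $\|w\|^2\preceq\mathcal N$. By convexity of $|v|^4$, we also have $\mathcal E\geq(Hw,w)\geq c\eps^2\|w\|_\Sigma^2-C\|w\|^2$. We can therefore choose $\Lambda\preceq1$ such that
\begin{equation}\label{coer}
\|w\|_\Sigma^2\preceq\mathcal F\preceq\|w\|_\Sigma^2 .
\end{equation}

\subsection{End of the proof of Theorem \ref{th1}}

By (\ref{resid}) and (\ref{boot}), $\mathfrak e\preceq\kappa^{2a-2\delta/3}$ on $[0,T]$. Hence $|\dot{\mathcal F}|\preceq\kappa^{3a-\delta}$. Since $T\leq\kappa^{-a+\delta}$, it follows from (\ref{coer}) that
\begin{equation}\label{wfin}
\|w(t)\|_\Sigma\preceq\kappa^a,\qquad0\leq t\leq T .
\end{equation}

If $a\leq1/2$, then $|\dot\mu|\preceq\kappa+\mathfrak e\preceq\kappa^{2a-2\delta/3}$, so that $|\mu(t)-\mu^0|\preceq\kappa^a$.

If $a>1/2$, we use the Hamiltonian of (\ref{Jos}),
$$
\mathcal H=\frac12\sum_j\chi_j\mu_j^2-\sum_j\sum_{l\neq j}J_{jl}\cos(\theta_j-\theta_l).
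$$
Since $J_{jl}=J_{lj}$, we have $\dot{\mathcal H}=\sum_j\chi_j(\mu_jB_j+\beta_jA_j)=\tO(\kappa^{4a-1-\delta})$. Thus $\mathcal H$ varies by $\tO(\kappa^{3a-1})$ on $[0,T]$, and
$$
|\mu(t)|^2\preceq|\mu(0)|^2+\kappa+\kappa^{3a-1}\preceq\kappa^{4a-2}.
$$

In both cases $\mu(t)$ stays in the interior of $I^k$, and the two inequalities in (\ref{boot}) are strict. Therefore $T=\kappa^{-a+\delta}$. The improved bounds give $\mathfrak e\preceq\kappa^{2a}$, and (\ref{res2}) follows from (\ref{AB}). The bound (\ref{res1}) follows from (\ref{wfin}) and $\|Z\|_\Sigma\preceq\kappa$. Finally, (\ref{res1}) and Lemma \ref{well} imply
\begin{equation}\label{mass}
n_j(t)=\|\eta_j(\mu_j(t))\|^2+\tO(\kappa^a),
\end{equation}
which proves the assertion on the masses. \qed

\section{Asymptotic behaviour of $\chi_j$ and $J_{jl}$}

In this section $\mu=0$. We first describe the geometry of the barrier. The Agmon geodesics issuing from $\partial\Omega_j$ are the trajectories of $\ddot x=\frac12\nabla V(x)$ released at rest from $\partial\Omega_j$. Such a trajectory is an even function of time $t$. The starting point and $t^2$ are thus smooth coordinates in an exterior collar of $\partial\Omega_j$. In this collar, $\sigma_j=\int_0^tV\,dt'$ is $t^3$ times a smooth positive function. It follows that
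$$
\xi_j=\big(\tfrac32\sigma_j\big)^{2/3}
$$
is smooth up to $\partial\Omega_j$, with $\xi_j|\nabla\xi_j|^2=V$ in the collar and $|\nabla\xi_j|^3=|\nabla V|$ on $\partial\Omega_j$. A minimizing geodesic has no cut point before its end. Hence $\sigma_j$ is also smooth near the interior points of a geodesic of length $S$ that joins $\Omega_j$ to another well.

For the prefactor of $J_{12}$ we use the following non-degeneracy condition.

\vspace{.2cm}
\noindent(G)\quad{\em We have $k=2$, and the set $\{V>0,\ \sigma_1+\sigma_2=S\}$ is a single arc $\gamma$, with ends $x_j\in\partial\Omega_j$. At the point $x_*\in\gamma$ where $\sigma_1=\sigma_2$, the Hessian of $\sigma_1+\sigma_2$ restricted to the normal space of $\gamma$ has determinant $h_*>0$.}

\vspace{.2cm}
\noindent Under (G), let $\ell_j$ be the Jacobian at $x_j$, for the Euclidean surface measures, of the map from $\partial\Omega_j$ to $\{\sigma_j=S/2\}$ defined by the geodesics. For $d=1$ and $k=2$, condition (G) always holds, with $h_*=\ell_1=\ell_2=1$.

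\begin{theo}\label{th2}
As $\eps\to0$, we have $\chi_j\to|\Omega_j|$. If $S_{jl}=S$, then $J_{jl}>0$ and $\eps\log J_{jl}\to-S$. If (G) holds, then
\begin{equation}\label{Jsharp}
J_{12}\underset{\eps\to0}{\sim}\frac{\eps^2}{\pi}\,(2\pi\eps)^{(d-1)/2}\left(\frac{|\nabla V(x_1)|\,|\nabla V(x_2)|}{h_*\,\ell_1\ell_2}\right)^{1/2}e^{-S/\eps}.
\end{equation}
\end{theo}

\begin{proof}
We shall use the bounds (\ref{low}) from Section 6, and the following result of Hastings and McLeod \cite{HM}. A solution of
\begin{equation}\label{PII}
q''=yq+2q^3
\end{equation}
that tends to zero as $y\to+\infty$ is asymptotic to $\lambda\,\mathrm{Ai}(y)$ for some $\lambda$, which determines it. It oscillates as $y\to-\infty$ if $0<\lambda<1$, it has a real pole if $\lambda>1$, and it is positive on $\R$ if $\lambda=1$. We denote the last solution by $q$. It is the only positive solution on $\R$. Indeed, a positive solution with a nonnegative derivative at some $y>0$ blows up, so a global one decreases to zero.

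\vspace{.2cm}
{\bf Step 1. Limit of $\chi_j$.} The function $\eta_j$ minimizes
$$
\int\Big(\eps^2|\nabla f|^2+|V|\one_{\Omega_j^c}f^2+\frac12\big(f^2-|V|\one_{\Omega_j}\big)^2\Big)dx ,
$$
and the minimum tends to zero. Hence $\eta_j^2\to|V|\one_{\Omega_j}$ in $L^2$. For $\phi\in C_c^\infty(\Omega_j)$, let $h=\phi/(2|V|)$. Since $\rho_j=L_+^{-1}\eta_j$,
$$
(\eta_j,\rho_j)\geq2(\eta_j,\eta_jh)-(L_+\eta_jh,\eta_jh)=\int\big(2\eta_j^2h-\eps^2\eta_j^2|\nabla h|^2-2\eta_j^4h^2\big)\longrightarrow\int\Big(\phi-\frac{\phi^2}2\Big).
$$
Letting $\phi\to1$ gives $\liminf\chi_j\geq|\Omega_j|$. Conversely, $2\|\eta_j\rho_j\|^2\leq(L_+\rho_j,\rho_j)=(\eta_j,\rho_j)$. For every neighbourhood $U$ of $\overline\Omega_j$, Lemma \ref{well} gives $(\eta_j,\rho_j)\leq|U|^{1/2}\|\eta_j\rho_j\|+o(1)$. Thus $\limsup\chi_j\leq|U|$.

\vspace{.2cm}
{\bf Step 2. Exponential rate of $J_{jl}$.} We know that $|J_{jl}|\preceq\kappa$. Let $0\leq\zeta\leq1$, with $\zeta\eta_j$ and $\zeta\eta_l$ in $\Sigma$. Integrating $\zeta(\eta_lP\eta_j-\eta_jP\eta_l)$ by parts, we find
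\begin{equation}\label{flux}
J_{jl}=\eps^2\int\nabla\zeta\cdot(\eta_l\nabla\eta_j-\eta_j\nabla\eta_l)+\int(1-\zeta)(W_j-\eta_j^2)\eta_j\eta_l+\int\zeta(W_l-\eta_l^2)\eta_j\eta_l .
\end{equation}
Choose $\zeta=\eta_j/(\eta_j+\eta_l)$. Then $(1-\zeta)\eta_j\leq\eta_l$ and $\zeta\eta_l\leq\eta_j$, so that
\begin{equation}\label{cap}
J_{jl}=\eps^2\int(\eta_j+\eta_l)^2|\nabla\zeta|^2dx+\tO(\kappa^2).
\end{equation}
By (\ref{low}), the functions $v_\eps=-\eps\log\eta_j$ are locally uniformly Lipschitz and tend to zero in $\Omega_j$. They satisfy $|\nabla v_\eps|^2=|V|-W_j+\eta_j^2+\eps\Delta v_\eps$. By weak lower semicontinuity, any locally uniform limit $v$ satisfies $|\nabla v|^2\leq|V|\one_{\Omega_j^c}$ almost everywhere. Hence $v\leq\sigma_j$ on $\{\sigma_j<S\}$, and the same holds for the index $l$.

Let $S_{jl}=S$ and $\delta>0$. There is then a fixed connected smooth domain, meeting both $\Omega_j$ and $\Omega_l$, on which $\eta_j+\eta_l\geq e^{-(S/2+\delta)/\eps}$. Since $\zeta\to1$ in $\Omega_j$ and $\zeta\to0$ in $\Omega_l$, the Poincar\'e inequality bounds $\int|\nabla\zeta|^2$ from below on this domain. By (\ref{cap}), $J_{jl}\geq c_\delta\eps^2e^{-(S+2\delta)/\eps}$ for small $\delta$, which proves the second assertion.

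\vspace{.2cm}
{\bf Step 3. The boundary layer.} For $x\in\partial\Omega_j$, let $G=|\nabla V(x)|$ and $\mathbf n=\nabla V(x)/G$. We claim that
\begin{equation}\label{layer}
(\eps G)^{-1/3}\,\eta_j\big(x+(\eps^2/G)^{1/3}Y\big)-\sqrt2\,q(Y\cdot\mathbf n)\longrightarrow0,
\end{equation}
uniformly for $x\in\partial\Omega_j$ and bounded $Y$. (More precise statements for a single well are proved in \cite{GP,KS}.)

The rescaled functions are locally bounded by the Keller--Osserman estimate. They are bounded from below on a ball where $Y\cdot\mathbf n$ is sufficiently negative, by comparison with a multiple of the first Dirichlet eigenfunction. Along subsequences they thus converge to positive solutions of $\Delta\nu=(Y\cdot\mathbf n)\nu+\nu^3$ on $\R^d$.

By the comparison principle \cite{BO}, every such solution lies, in a large ball, between the positive solution with zero boundary values and the increasing limit of the solutions whose boundary values tend to $+\infty$. Letting the radius tend to infinity produces a minimal and a maximal positive solution on $\R^d$. Both are invariant under translations orthogonal to $\mathbf n$, so both equal $\sqrt2\,q(Y\cdot\mathbf n)$. This proves (\ref{layer}).

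\vspace{.2cm}
{\bf Step 4. The tail under the barrier.} Assume (G). Let $K$ be the union of $\partial\Omega_j$ and the part of $\gamma$ from $x_j$ to $x_*$. We work in the part $\{V\geq0\}$ of a small neighbourhood of $K$, where $\xi=\xi_j$ is smooth. Let $b>0$ solve the transport equation
$$
\operatorname{div}(b^2\nabla\xi)=0,\qquad b=\sqrt2\,|\nabla V|^{1/3}\ \text{ on }\partial\Omega_j ,
$$
and put $y=\eps^{-2/3}\xi$ and $\cA_j=\eps^{1/3}b\,\mathrm{Ai}(y)$. For any function $\phi(y)$, a direct computation gives
$$
H\big(\cA_j\phi(y)\big)=-\cA_j\Big[\eps^{2/3}|\nabla\xi|^2\Big(\phi''+2\frac{\mathrm{Ai}'}{\mathrm{Ai}}\phi'\Big)+\eps^2\frac{\Delta b}b\,\phi\Big].
$$
Fix $\alpha\in(0,1)$ and set $\cA^\pm=\cA_j\,(1\pm\alpha\mp y^{-1/2})$. We have $\mathrm{Ai}'/\mathrm{Ai}\leq-\sqrt y$ and $y\leq C\eps^{-2/3}$. Hence $\pm H\cA^\pm\geq c\eps^{2/3}y^{-1}\cA_j$ for $y\geq1$. Since $\cA_j^2\leq C\eps^{2/3}\mathrm{Ai}(y)^2$, it follows that for $y_0$ large,
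$$
H\cA^+\geq0,\qquad H\cA^-+(\cA^-)^3\leq0\qquad\text{in }\{y\geq y_0\}.
$$
By (\ref{layer}), $\eta_j/\cA_j\to q(y_0)/\mathrm{Ai}(y_0)$ on $\{y=y_0\}$. Increasing $y_0$ if necessary, we thus have $\cA^-<\eta_j<\cA^+$ on this surface for small $\eps$.

Let $v$ be either $(\eta_j-\cA^+)_+$ or $(\cA^--\eta_j)_+$ in $\{y\geq y_0\}$, extended by zero to $\{y<y_0\}$ and to $\Omega_j$. Then $Pv\leq0$ in a fixed neighbourhood of $K$. Let $\psi\geq0$ be a cut-off function supported in this neighbourhood and equal to $1$ near $K$. We have
$$
P(\psi v)\leq f:=-\eps^2(2\nabla\psi\cdot\nabla v+v\Delta\psi),\qquad\|e^{\sigma_j/\eps}f\|\preceq1 .
$$
With $\operatorname{dist}$ denoting the Agmon distance, let $\Phi=\max(S/2-\operatorname{dist}(\cdot,x_*),-1)$. We have $\Phi\leq\sigma_j$. Equality at a point where $V>0$ forces $\sigma_1+\sigma_2=S$ and $\sigma_j\leq S/2$, so by (G) this point belongs to $K$. Thus $\Phi\leq\sigma_j-c$ on the support of $f$. Since $P^{-1}$ preserves positivity, Lemma \ref{agmon} gives
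$$
0\leq\psi v\leq P^{-1}f\preceq e^{-(\Phi+c)/\eps}.
$$
Near $x_*$ we have $\Phi\geq\sigma_j-c/2$, and so $v=o(\cA_j)$ there. As $\alpha$ is arbitrary, $\eta_j/\cA_j\to1$ uniformly near $x_*$. Interior elliptic estimates on balls of radius $\eps$ then give $\eps\nabla(\eta_j/\cA_j)\to0$, that is,
\begin{equation}\label{wkb}
\eta_j=(1+o(1))\cA_j,\qquad\eps\nabla\eta_j=-(\nabla\sigma_j+o(1))\cA_j\qquad\text{near }x_* .
\end{equation}
The transport equation gives $b^2|\nabla\xi|=2|\nabla V(x_j)|/\ell_j$ at $x_*$. Together with $\mathrm{Ai}(y)\sim(4\pi)^{-1/2}y^{-1/4}e^{-\frac23y^{3/2}}$, this yields
\begin{equation}\label{amp}
\sqrt{V(x_*)}\,\cA_j(x_*)^2\sim\frac{\eps\,|\nabla V(x_j)|}{2\pi\ell_j}\,e^{-S/\eps}.
\end{equation}

{\bf Step 5. Proof of (\ref{Jsharp}).} In (\ref{flux}) we take $\zeta=\phi(\sigma_1)$, where $\phi$ decreases from $1$ to $0$ on a short interval around $S/2$. The last two integrals are $\tO(\kappa e^{-c/\eps})$. By (G), so is the part of the first integral away from $x_*$. Near $x_*$ we use (\ref{wkb}) and the coarea formula, and obtain
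$$
J_{12}\sim\eps\int(-\phi'(s))\int_{\{\sigma_1=s\}}\frac{\nabla\sigma_1}{|\nabla\sigma_1|}\cdot(\nabla\sigma_1-\nabla\sigma_2)\,\cA_1\cA_2\,d\mathcal H^{d-1}\,ds ,
$$
where the inner integral is restricted to a neighbourhood of $x_*$. On $\gamma$ we have $\nabla\sigma_2=-\nabla\sigma_1$. By Laplace's method, uniformly in $s$, the inner integral is asymptotic to $\eps^{(d+1)/2}\kappa$ times a positive continuous function of $s$. At $s=S/2$ it is asymptotic to
$$
2\sqrt{V(x_*)}\,\cA_1(x_*)\cA_2(x_*)\,(2\pi\eps)^{(d-1)/2}h_*^{-1/2}.
$$
We let the interval shrink to $S/2$ after taking $\eps\to0$. Then (\ref{amp}) gives (\ref{Jsharp}).
\end{proof}

\section{Josephson oscillations in the case $k=2$}

Let $k=2$, and write $J=J_{12}$. Condition (G) is not assumed. The Josephson frequency $\omega>0$ is defined by
$$
\omega^2=2J\Big(\frac1{\chi_1}+\frac1{\chi_2}\Big).
$$
By Theorem \ref{th2}, $\kappa^{1/2}\preceq\omega\preceq\kappa^{1/2}$. Under (G), the leading term of $\omega$ is explicit, and for $d=1$ it is given by (\ref{omega1}).

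\begin{theo}\label{th3}
Let $1/2<a<3/4$, $0<\delta<a-1/2$ and $M\geq1$. For $\eps$ sufficiently small, the following holds. Let $\theta^0\in\R^2$, $|\mu^0|\leq M\omega$, and let $\varphi$ solve
$$
\varphi''+\sin\varphi=0,\qquad\varphi(0)=\theta_1^0-\theta_2^0,\qquad\varphi'(0)=\frac{\mu_2^0-\mu_1^0}\omega .
$$
Assume that $\varphi$ is away from the separatrix, in the sense that $|\frac12\varphi'(0)^2-\cos\varphi(0)-1|\geq1/M$. Let $u$ solve (\ref{GP}) with $\|u(0)-\Psi_0(\theta^0,\mu^0)\|_\Sigma\leq\kappa^a$. Then, for $0\leq t\leq\kappa^{-a+\delta}$, the bound (\ref{res1}) holds with
\begin{equation}\label{pend}
|\theta_1(t)-\theta_2(t)-\varphi(\omega t)|+\Big|\frac{\mu_2(t)-\mu_1(t)}\omega-\varphi'(\omega t)\Big|\preceq\kappa^\delta ,
\end{equation}
and the mass in the first well satisfies
\begin{equation}\label{pop}
n_1(t)-n_1(0)=-\frac{2J}\omega\Big[\varphi'(\omega t)-\varphi'(0)+\tO(\kappa^\delta)\Big].
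\end{equation}
\end{theo}

\begin{rem}
The time interval contains $\kappa^{1/2-a+\delta+o(1)}$ periods. Below the separatrix, the theorem describes plasma oscillations of finite amplitude. Above it, the phase difference runs and $\mu_2-\mu_1$ keeps its sign: the current alternates and the imbalance is self-trapped.
\end{rem}

\begin{proof}
The assumptions of Theorem \ref{th1} hold for small $\eps$. Put $\nu=a-1/2$, $\tau=\omega t$ and
$$
z(\tau)=\Big(\theta_1-\theta_2,\ \frac{\mu_2-\mu_1}\omega\Big).
$$
By (\ref{res2}), $z$ solves the pendulum system with an error $e(\tau)=\tO(\kappa^{2\nu})$, on an interval of length $\tO(\kappa^{-\nu+\delta})$. Its initial value differs from $(\varphi(0),\varphi'(0))$ by $\tO(\kappa^\nu)$. The pendulum energy of $z$ therefore changes by $o(1)$. So $z$ remains in a fixed invariant set on which the energy is bounded and stays away from the separatrix value $1$.

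On this set, the pendulum flow $\Pi_\tau$ is periodic modulo $2\pi$, with a period which is a smooth function of the energy. Differentiating the periodicity relation gives $\|D\Pi_\tau\|\leq C(1+\tau)$. The identity
$$
z(\tau)-\Pi_\tau(z(0))=\int_0^\tau D\Pi_{\tau-s}(z(s))\,e(s)\,ds
$$
shows that the left side of (\ref{pend}) is $\tO((1+\tau)\kappa^\nu+(1+\tau)^2\kappa^{2\nu})=\tO(\kappa^\delta)$.

By (\ref{res2}), $\chi_1\mu_1+\chi_2\mu_2$ varies by $\tO(\kappa^a)$. Together with (\ref{pend}), this gives $|\mu|\preceq\kappa^{1/2}$ and
$$
\chi_1(\mu_1(t)-\mu_1(0))=-\frac{2J}\omega\big[\varphi'(\omega t)-\varphi'(0)+\tO(\kappa^\delta)\big].
$$
Finally, (\ref{mass}) gives $n_1=\|\eta_1(0)\|^2+\chi_1\mu_1+\tO(\kappa^a)$, and (\ref{pop}) follows.
\end{proof}

\section{Proof of Lemma \ref{agmon}}

Let $\Xi$ be a smooth compactly supported vector field with $\Xi\cdot\nabla V=1$ near $\{V=0\}$. Put $\lambda=\eps^{2/3}$ and $\phi(s)=\max(-1,\min(s,1))$. Integrating $|f|^2\operatorname{div}(\phi(V/\lambda)\Xi)$ by parts, we get
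$$
\lambda^{-1}\int_{\{|V|<\lambda\}}|f|^2dx\leq C\|f\|^2+C\|f\|\,\|\nabla f\| .
$$
Hence
$$
\lambda\|f\|^2\leq\int|V||f|^2dx+C\lambda^2\|f\|^2+C\lambda^{1/2}\|f\|\,\|\eps\nabla f\| ,
$$
which implies $P\geq c\eps^{2/3}$. In particular, $\|f\|_\Sigma^2\leq C\eps^{-2}(Pf,f)$.

Fix $\alpha\in(0,1)$. Let $\Phi_\alpha=(1-\alpha)\Phi$, $z=e^{\Phi_\alpha/\eps}v$ and $g=e^{\Phi_\alpha/\eps}f$. We multiply the equation for $v$ by $e^{2\Phi_\alpha/\eps}\bar v$ and integrate. The real and imaginary parts give
$$
(Pz,z)-\int(|\nabla\Phi_\alpha|^2+\mu)|z|^2dx\leq\|g\|\,\|z\|,\qquad|\tau|\,\|z\|\leq\|g\|+C\|\eps\nabla z\| .
$$
Since $|\nabla\Phi_\alpha|^2\leq(1-\alpha)|V|$ and $\mu\leq\eps\ll\eps^{2/3}$, the left side of the first inequality is at least $\frac\alpha2(Pz,z)$. These two inequalities give the first estimate of the lemma with $\Phi_\alpha$ in place of $\Phi$, and with a constant $C_\alpha\eps^{-C}$. Returning to $\Phi$ costs a factor $C\eps^{-1}e^{C\alpha/\eps}$, and $\alpha$ is arbitrary.

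If $\tau=0$, Kato's inequality gives $-\eps^2\Delta|v|\leq\eps|v|+|f|$. Since $d\leq3$, the local maximum estimate on the ball $B$ of centre $x$ and radius $\eps$ yields
$$
|v(x)|\leq C\eps^{-d/2}\big(\|v\|_{L^2(B)}+\|f\|_{L^2(B)}\big).
$$
The weight $e^{\Phi/\eps}$ varies by a bounded factor on $B$, and the $L^\infty$ bound follows. \qed

\section{Proof of Lemma \ref{well}}

We write $\eta=\eta_j$ and $\rho=\rho_j$. By compactness, it suffices to prove the estimates along sequences with $\eps\to0$ and $\mu\to\mu_0\in[-\mu_*,0]$. The set $\Omega=\Omega_j\cap\{V<\mu_0\}$ is nonempty and connected, because $[-\mu_*,0]$ contains no critical value of $V$.

\vspace{.2cm}
{\bf First step: existence and pointwise bounds.} The operator $H_j-\mu$ has a negative eigenvalue. Minimization in $\Sigma$ therefore gives a positive solution, which is unique by the argument of \cite{BO}. The maximum principle gives $\eta\leq C$. Since
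$$
(P-\mu)\eta=(W_j-\eta^2)\eta\leq C\one_{\Omega_j},
$$
we have $0<\eta\leq C(P-\mu)^{-1}\one_{\Omega_j}$. By Lemma \ref{agmon}, $\|e^{D_j/\eps}\eta\|\preceq1$. A second application of the lemma to the equation gives $\|\eta\|_j\preceq1$.

On a ball compactly contained in $\Omega$, a small fixed multiple of the first Dirichlet eigenfunction is a subsolution, and so it lies below $\eta$. We also apply Harnack's inequality and interior gradient estimates on balls of radius $\eps$. This gives
\begin{equation}\label{low}
\eta\geq c_K\ \text{ on compact sets }K\subset\Omega,\qquad\eps|\nabla\eta|\leq C_K\eta\ \text{ on compact sets }K\subset\R^d .
\end{equation}

{\bf Second step: spectral gaps.} Fix $\alpha>0$. Let $U$ be the component of $\{V<\mu_0+\alpha'\}$ that contains $\Omega$. By (\ref{low}), for $\alpha'>0$ small enough we have $\eta\geq e^{-\alpha/\eps}$ on $U$. For real $f\in\Sigma$, let $\lambda_f$ be the mean of $f/\eta$ over $U$, and let $\tilde f=f-\lambda_f\eta$. The identity $(L_-f,f)=\eps^2\int\eta^2|\nabla(f/\eta)|^2$ and the Poincar\'e inequality give
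$$
\int_U\tilde f^2dx\leq C_\alpha\eps^{-2}e^{2\alpha/\eps}(L_-f,f).
$$
Outside $U$, the potential of $H_j-\mu$ is at least $c_\alpha|V|-\eps$. Hence
$$
L_-\geq c_\alpha P-\eps-C\one_U\geq c'_\alpha\eps^{2/3}-C\one_U .
$$
We apply this to $\tilde f$, and note that $(L_-\tilde f,\tilde f)=(L_-f,f)$. Since $\alpha$ is arbitrary,
\begin{equation}\label{gap}
\inf_{\lambda\in\R}\|f-\lambda\eta\|^2\preceq(L_-f,f).
\end{equation}
Now $(L_+f,f)=(L_-f,f)+2\|\eta f\|^2$ and $\|\eta^2\|\geq c$, so (\ref{gap}) implies $\|f\|^2\preceq(L_+f,f)$.

By the implicit function theorem, $\eta$ is smooth in $\mu$, with
$$
L_+\rho=\eta,\qquad L_+\partial_\mu\rho=2\rho-6\eta\rho^2 .
$$
In particular $\|\rho\|\preceq1$. By the Cauchy--Schwarz inequality,
$$
(\eta,\rho)\geq\frac{\|\eta\|^4}{(L_+\eta,\eta)}=\frac{\|\eta\|^4}{2\|\eta^2\|^2}\geq c .
$$
Together with (\ref{gap}), this gives $\|f\|^2\preceq(L_-f,f)+(f,\rho)^2$. We have proved that $\|f\|^2\preceq(\cL_jf,f)$ for all $f\in\Sigma$.

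\vspace{.2cm}
{\bf Third step: weighted bounds.} If $v=L_+^{-1}f$, then $(P-\mu)v=f+(W_j-3\eta^2)v$. We have $\|v\|\preceq\|f\|$ and $e^{D_j/\eps}|W_j-3\eta^2|\preceq1$. Lemma \ref{agmon} thus gives $\|v\|_j\preceq\|e^{D_j/\eps}f\|$, and the bounds on $\rho$ and $\partial_\mu\rho$ follow. Consequently, the operator $Y=\cL_j-(P-\mu)$ satisfies
\begin{equation}\label{Y}
\|e^{D_j/\eps}Yf\|\preceq\|f\| .
\end{equation}
The bound on $\cL_j^{-1}$ follows from $\cL_j^{-1}=(P-\mu)^{-1}(1-Y\cL_j^{-1})$. \qed

\section{Proof of Lemma \ref{qp}}

We write $\cL=\cL_j$, and regard multiplication by $i$ as a skew-adjoint operator on the real Hilbert space $L^2$. It commutes with $P$ but not with $\cL$. By Lemma \ref{well}, the operator
$$
R(\tau)=(\cL+i\tau)^{-1},\qquad\tau\in\R,
$$
exists and satisfies $\|R(\tau)\|\preceq1$ and $R(\tau)^*=R(-\tau)$. With $R_0(\tau)=(P-\mu+i\tau)^{-1}$, we have $R=R_0-R_0YR$. Lemma \ref{agmon} and (\ref{Y}) then give $\|R(\tau)\|\preceq(1+|\tau|)^{-1}$.

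\vspace{.2cm}
{\bf First step: definition of $X_j$ and proof of (i).} By the spectral theorem, $\frac1\pi\int_{-n}^nR_0(\tau)\,d\tau\to1$ strongly as $n\to\infty$. Hence the strong limit
$$
G=\lim_{n\to\infty}\frac1\pi\int_{-n}^nR(\tau)\,d\tau=1-\frac1\pi\int_\R R_0(\tau)YR(\tau)\,d\tau
$$
exists and is self-adjoint. We set
$$
X_j=-iGi-1=-i(G-1)i .
$$
By Lemma \ref{agmon} and (\ref{Y}),
$$
\|e^{D_j/\eps}R_0YRf\|\preceq(1+|\tau|)^{-2}\|f\|,\qquad\|R_0YRf\|_\Sigma\preceq(1+|\tau|)^{-3/2}\|f\| .
$$
Both bounds are integrable in $\tau$. Moreover, $\partial_\mu\cL$ is a bounded operator of norm $\tO(1)$, and
$$
\partial_\mu G=-\frac1\pi\int_\R R(\tau)(\partial_\mu\cL)R(\tau)\,d\tau .
$$
This proves (i).

\vspace{.2cm}
{\bf Second step: proof of (ii).} The operator $T=\cL^{-1/2}i\cL^{-1/2}$ is bounded, skew-adjoint and injective. We have $R(\tau)=\cL^{-1/2}(1+\tau T)^{-1}\cL^{-1/2}$, and the symmetric part of $(1+\tau T)^{-1}$ is $(1+\tau^2|T|^2)^{-1}$. By monotone convergence,
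$$
(Gf,f)=\big\||T|^{-1/2}\cL^{-1/2}f\big\|^2 .
$$
For $f\in\Sigma$, we have $\cL^{-1/2}if=T\cL^{1/2}f$, so that $(Gif,if)=\||T|^{1/2}\cL^{1/2}f\|^2$. By the Cauchy--Schwarz inequality,
$$
\|f\|^4=(\cL^{1/2}f,\cL^{-1/2}f)^2\leq(Gif,if)(Gf,f)\leq\|G\|\,\|f\|^2\,((1+X_j)f,f).
$$
Since $\|G\|\preceq1$, (ii) follows by density.

\vspace{.2cm}
{\bf Third step: proof of (iii).} On the domain of $\cL$, we have
$$
\cL R(\tau)i=i-\tau\,iR(\tau)i=iR(\tau)\cL .
$$
For $f$ in this domain, it follows that
$$
(R(\tau)if,\cL f)=(iR(\tau)\cL f,f)=-(\cL f,R(-\tau)if).
$$
Integration over $[-n,n]$ gives $(Gif,\cL f)=0$, that is, $((1+X_j)f,i\cL f)=0$. Thus
$$
(X_jf,-i\cL f)=(f,i\cL f).
$$
By (i), this identity extends to all $f\in\Sigma$. If $(f,i\rho_j)=0$, then $\cL f=(H_j-\mu+2\eta_j^2)f+\eta_j^2\bar f$, and the right side equals $(f,i\eta_j^2\bar f)=\Im\int\eta_j^2f^2$. \qed

\end{document}
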